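# Normal Forms for Almost-Toric Fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify almost-toric fibrations of closed symplectic four-manifolds over bases with non-empty boundary, up to nodal slides and nodal trades. The first part of the paper recalls the affine geometry of such bases. The second part studies certain concave functions on them, called fronts, and uses these to bring every base into an explicit normal form. In particular, the bases of any two almost-toric fibrations of a closed symplectic rational surface are related by nodal slides and trades. For two toric fibrations this is a conjecture of Symington, proved by Schmitz.

*Key words:* almost-toric systems; integral affine geometry; focus-focus singularities; nodal slides; mutations

*2020 Mathematics Subject Classification:* 37J35; 53D20; 53D35

## 1 Introduction

The model for classification results on integrable systems is the theorem of Delzant [1], which identifies closed toric manifolds with certain polytopes. In dimension four, Pelayo and Vũ Ngọc [12] extended it to semitoric systems, which have focus-focus singularities and a global circle action. Dropping the circle action leads to the *almost-toric* systems and fibrations of Symington [15]. Hohloch, Sabatini, Sepe and Symington [4] single out their classification as unsettled even in the compact case, and develop a language for studying them by surgery.

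The main invariant of an almost-toric fibration is its base, a surface with a $\mathbb Z$-affine structure that is singular at finitely many *nodes*. The leaf space of a compact almost-toric system is such a base, and its boundary is non-empty. A base with non-empty boundary determines the total space. Together with invariants of the focus-focus fibers it determines the fibration (cf. Zung [19], Symington [15] and Tang [16]). It therefore remains to find all the bases, and to decide which of them belong to the same symplectic manifold. Symington's two surgeries, the *nodal slide* and the *nodal trade*, change the base without changing the manifold. The question is whether they account for all the ambiguity.

Several partial answers are known. Leung and Symington [6] found the diffeomorphism types of the total spaces, by a reduction that does not preserve the symplectic form. Li, Min and Ning [8] showed that a rational or elliptic ruled surface admits an almost-toric fibration exactly when $c_1\cdot[\omega]>0$, and remarked that a complete combinatorial classification of the fibrations appears out of reach. For $\mathbb{CP}^2$, Vianna [17] constructed infinitely many bases and Smirnov [14] studied the possible monodromies. Symington [15, Conjecture 6.8] conjectured that two *toric* fibrations of a symplectic four-manifold are joined by a path of almost-toric ones. After special cases by Li, Min and Ning [7], Schmitz [13] proved that the two Delzant polygons are always related by slides and trades.

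We answer the question for all bases with non-empty boundary. Our results are the following.

**(A)** Two almost-toric bases homeomorphic to a disk are related by nodal slides and trades if and only if their total spaces are symplectomorphic. If they have no corners, slides suffice (see Theorem 5.3).

**(B)** The equivalence classes in (A) are in bijection with the tuples $(T,\ell,n;a_1,\dots,a_k)$ satisfying
$$T>0,\qquad \ell\ge0,\qquad T>a_1\ge\dots\ge a_k>0,\qquad 2\ell+(12-n)T>a_1+\dots+a_k .$$
Here $k\geq 0$ and $n$ are integers, with $3\le n\le 11$ if $\ell=0$ and $n\ge4$ if $\ell>0$. A tuple with $n=4$ also carries a parity. Each class has an explicit normal form (see Theorems 4.5 and 5.3).

**(C)** Two bases that are annuli or Möbius bands are related by nodal slides if and only if there is a symplectomorphism of the total spaces matching the preimages of the boundaries (see Theorem 5.4).

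**(D)** Every almost-toric base of a closed toric four-manifold comes from its Delzant polygon by slides and trades. Every almost-toric base of a closed monotone four-manifold is given by a $T$-polygon. In particular, the bases of $\mathbb{CP}^2$ are exactly those given by Markov triangles (see Corollaries 5.5 and 5.6).

Result (A) extends the theorem of Schmitz from toric fibrations to all almost-toric fibrations of rational surfaces. The idea of a canonical form organized by a height function, with some nodes left behind on its level curves, is due to Schmitz [13]. It relies on the tropical wave fronts of Mikhalkin and Shkolnikov [11], and applies to a class of bases containing the Delzant polygons.

On a general base, a wave moving in from the boundary meets eigenlines of arbitrary slope. Many of them may converge at one point, and nothing obviously bounds the number of slides needed to continue. The main new step is Proposition 3.5, which resolves any such collision while lowering a non-negative integer. It is an affine counterpart of the flips studied by Hacking, Tevelev and Urzúa [3], and its descent is in the spirit of the minimal polygons of Kasprzyk, Nill and Prince [5]. We also use the classification of $T$-polygons from [5]. No rationality or genericity of the symplectic class is assumed.

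The results concern bases, hence fibrations up to symplectomorphism and up to changes near the focus-focus fibers. We do not treat closed bases, which do not arise from systems with a global moment map. Nor do we decide when two disks with corners are related by slides alone.

**Structure of the paper.** Part I, consisting of Section 2, fixes definitions and collects the facts that we use. Part II contains the proofs. Section 3 shows that every base is swept out by a front, Section 4 derives the normal forms, and Section 5 recovers them from the total space.

### Notation and conventions

- *Affine* means $\mathbb Z$-affine, and lengths are lattice lengths. An affine function is *primitive* if its differential is a primitive covector. Slopes are measured along primitive vectors. We write $y_+=\max(y,0)$.
- The manifold boundary of $B$ is $\partial B$. The topological boundary of a subset of $B$ is its *frontier*.
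- Angle coordinates have period $1$, so the volume of a total space is the area of its base. Homology and cohomology are identified by Poincaré duality.

# Part I. Primer on almost-toric bases

## 2 Nodal surfaces

This section describes bases and their surgeries in a form suited to piecewise affine functions. It then discusses the two building blocks of the normal forms, bands and $T$-polygons.

### 2.1 Definition and surgeries

The *standard node of multiplicity $m$* is the origin of $\mathbb R^2$, whose complement is given two charts. These are $(x,y)$, off the non-positive $x$-axis, and $(x-my_+,y)$, off the non-negative $x$-axis. The $x$-axis is the *eigenline*. An affine function near the node is an affine function of $y$.

**Definition 2.1.** A *nodal surface* is a compact connected surface $B$ with $\partial B\ne\varnothing$, together with finitely many interior points, the *nodes*, and an affine structure with corners on their complement. Each node must have a neighborhood isomorphic to a neighborhood of a standard node.

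A straight segment may pass through a node along its eigenline. A continuous function is *piecewise affine* if, near each point, it is affine on the cones of a finite fan, in a chart or in the standard coordinates at a node.

Suppose $f$ is affine on both sides of a rational straight segment. Away from nodes, $f=A-\beta\,\nu_+$ locally, where $A$ is affine and $\nu$ is a primitive affine function vanishing on the segment. The number $\beta$ is the *bend* of $f$. It is non-negative exactly when $f$ is concave there.

**Definition 2.2.** Let $\sigma$ be an embedded straight segment in the interior of $B$ that starts at a node, follows its eigenline and contains no other node. Let $v$ be its primitive direction. The *nodal slide* along $\sigma$ moves the node to the other end of $\sigma$. It changes the affine structure only along $\sigma$, in such a way that the bend of each function $f$ changes by
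$$\beta\longmapsto \beta-df(v). \tag{2.1}$$
A *nodal trade* creates a node by applying the same rule to an initial segment of the diagonal at a corner. The corner then disappears.

In the standard model, a slide just translates the singular point along the $x$-axis. A node of multiplicity $m$ counts as $m$ coincident nodes, which slides can separate. Slides preserve the underlying surface, the piecewise affine functions, lengths and areas.

Two nodal surfaces are *slide equivalent* if they become isomorphic after finitely many slides. They are *equivalent* if trades and their inverses are also allowed.

### 2.2 Total spaces

The base of an almost-toric fibration of a closed connected four-manifold is a nodal surface whenever its boundary is non-empty. We use the following facts. For (1)–(3) see Symington [15, Sections 5, 6 and 8] and Evans [2, Chapter 8 and Section 9.1]. For (4) see Leung and Symington [6, Table 1].

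**Theorem 2.3.** *Let $B$ be a nodal surface.*

1. *It is the base of an almost-toric fibration of a closed manifold $(M,\omega)$. If $D$ is the preimage of $\partial B$, then $B$ determines $(M,\omega,D)$ up to symplectomorphism, and $[D]=c_1$. Suppose a boundary circle has no corners, and the parallel circle at distance $s$ has length $L(s)$. Then its preimage has area $L(0)$ and self-intersection $-L'(0)$.*
2. *Up to symplectomorphism, slides preserve $(M,\omega,D)$ and trades preserve $(M,\omega)$.*
3. *Let a straight segment $\sigma$ join $\partial B$ to a node, and contain no other node. Suppose that near $\sigma$ there is an affine function that vanishes on $\partial B$, has slope one on $\sigma$ and equals $a$ at the node. Cutting along $\sigma$ and inserting a triangle with base of length $a$ on $\partial B$ removes the node. The manifold $M$ is a symplectic blow-up, of capacity $a$, of the total space of the resulting base. The exceptional sphere lies over $\sigma$.*
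4. *Either $B$ is a disk and $M$ is rational, or $B$ is an annulus or a Möbius band without corners and $M$ is a blow-up of a sphere bundle over $\mathbb T^2$. The number of nodes and corners is $\chi(M)$.*

### 2.3 Bands

A *band* is a nodal surface without corners, with a primitive affine function $G$ onto an interval $[s_0,s_1]$ whose extreme levels form the boundary. The levels of $G$ are closed straight lines, and the eigenline of each node lies in a level. Let $L(s)$ be the length of the level $s$.

**Lemma 2.4.** *The function $L$ is positive and piecewise affine, with integer slopes. Its slope drops by one at the level of each node and is otherwise locally constant. Every positive concave piecewise affine function with integer slopes occurs. Two bands with the same $L$ are slide equivalent, by an equivalence extending any given $G$-preserving isomorphism between the germs of their top boundaries.*

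*Proof.* Take a straight segment on which $G$ has slope one, running from the top to the bottom and missing the nodes. Cut the band along it, and also along horizontal segments running from the nodes to its right-hand copy. The result develops onto
$$\{s_0\le y\le s_1,\ 0\le x\le L(y)\}.$$
If $x$ is an affine coordinate to the left of a node at level $a$, then $x+(y-a)_+$ is one to its right. This gives the claim on slopes.

Conversely, any such region can be glued to a band. The band is determined by $L$ and by the $x$-coordinates of the nodes, and slides change these coordinates at will. For the last claim, choose the cutting segments in the two bands so that they correspond near the top. ∎

The operation of Theorem 2.3(3), applied to a node at level $a$ of a band with $s_0=0$, replaces $L(s)$ by $L(s)+(a-s)_+$.

### 2.4 $T$-polygons

A *$T$-polygon* is a convex lattice polygon $Q\subset(\mathbb R^2)^*$ with primitive vertices and with $0$ in its interior, such that an edge at lattice height $p$ has length $kp$ for some integer $k$. Let $n(Q)$ be the sum of the numbers $k$ over all edges.

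Put $f_Q=\min_{u\in Q}u$. If $w$ is the primitive inner normal of an edge, then $f_Q(w)=-p$, and $f_Q$ has bend $kp$ along the ray spanned by $w$. For $T>0$, start from the polygon $\{f_Q\ge -T\}$ and slide $k$ nodes along each such ray, from the vertex towards the origin. By (2.1) the boundary becomes straight. We obtain a nodal disk $B(Q,T)$ with $n(Q)$ nodes.

Sliding a node through the origin shears one half of the chart there. This replaces $Q$ by a *mutation*, and every mutation arises in this way [5, Section 2.2].

**Theorem 2.5** (Kasprzyk, Nill and Prince [5, Theorem 1.2]; see also Lutz [9]). *Up to mutation and $\mathrm{GL}(2;\mathbb Z)$ there are ten $T$-polygons, corresponding to the ten families of smooth del Pezzo surfaces. There is one for each $n\in\{3,5,6,\dots,11\}$. There are two for $n=4$, given by the toric surfaces $S^2\times S^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. The degree of the surface is $12-n$, and the boundary of $B(Q,T)$ has length $(12-n)T$.*

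# Part II. Classification

Throughout Sections 3 and 4, nodal surfaces have no corners and their nodes have multiplicity one. Trades and slides always achieve this.

## 3 Fronts

This section shows that, after finitely many slides, a wave moving in from the boundary sweeps out the whole surface (Theorem 3.6).

### 3.1 Definition and basic properties

**Definition 3.1.** Let $F\colon B\to[0,T]$ be piecewise affine, with maximum $T>0$ and $F^{-1}(0)=\partial B$. Its *core* is $K=F^{-1}(T)$. We call $F$ a *front of height $T$* if the following holds. Certain nodes $a\notin K$, called *active*, each have a *leg*. This is a straight segment running along the eigenline from $a$ to a point of $K$, on which $F$ increases with constant slope $p(a)\in\mathbb Z_{>0}$, the *index* of $a$. Moreover:

- **(F1)** legs that meet outside $K$ are nested, and every node on a leg and outside $K$ is active;
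- **(F2)** away from $K$ and the legs, $F$ is affine and primitive;
- **(F3)** along the legs, outside $K$, the bend of $F$ is the sum of the indices of the legs through the point.

Nodes in $K$ are *free*. Nodes that are neither free nor active are *parked*. The *complexity* of $F$ is the pair
$$\Big(\text{number of free nodes},\ \sum_{a\text{ active}}p(a)\Big),$$
ordered lexicographically.

Fronts exist: take $\min(h,T)$, where $h$ is the affine distance from $\partial B$ and $T$ is small. By (F2), the eigenline of a parked node lies in a level of $F$. By (2.1), $F$ remains a front when active nodes slide up their legs.

**Lemma 3.2.** *A front is concave along every straight segment that misses the nodes. For $s<T$ the set $\{F\ge s\}$ is homeomorphic to $B$. The core is connected.*

*Proof.* By (F2) and (F3), $F$ is locally concave outside $K$. On a segment it therefore cannot drop below its maximum between two points of $K$, and concavity follows.

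Slide the active nodes above the level $s$. Then $\{F\le s\}$ lies in a union of bands, and so it is a collar of $\partial B$. This gives the second claim. Finally, $K$ is the decreasing intersection of the compact connected sets $\{F\ge s\}$. ∎

Let $z$ be a point of the frontier of $K$ that is not a node, and take a chart centered at $z$. Near $z$, the function $F-T$ is the minimum of its linear pieces, so $K$ is locally a convex cone. The pieces outside $K$ are primitive, and they meet exactly along the legs ending at $z$. Suppose $k$ legs of index $p$ leave $z$ in the primitive direction $w$. Then the two adjacent pieces $u,u'$ satisfy
$$u(w)=u'(w)=-p,\qquad \text{length of }[u,u']=kp. \tag{3.1}$$

### 3.2 Prolongations

A front $F'$ of height $T'\ge T$ on the same nodal surface *prolongs* $F$ if $\min(F',T)=F$ and no node lies in $\{T\le F'<T'\}$. The two fronts then have the same complexity. A front is *maximal* if it has no prolongation of greater height.

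**Lemma 3.3.** *Every front has a maximal prolongation.*

*Proof.* First, two prolongations agree up to the smaller of their heights. Indeed, suppose they agree up to a level $s\geq T$ that is below both heights. For both, this level is the frontier of the set where the function is less than $s$, and it contains no node. Near each of its points, either function is affine or is the minimum of two affine functions, and these pieces already occur below the level. So the two functions agree near the level, and by compactness they agree up to a higher one.

Next, the heights of the prolongations are bounded. For $s\ge T$ the length of the level $s$ is a fixed affine function of $s$, since the corners of the level move along straight legs. This function is positive, and its integral is at most the area of $B$.

Let $T_*$ be the supremum of the heights, and choose prolongations $F_i$ with heights tending to $T_*$. They converge uniformly to a function $F_*$ with maximum $T_*$, and $F_*=F_i$ below the height of $F_i$. We must show that $F_*$ is piecewise affine.

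Near $\partial B$ all the $F_i$ equal $F$. Near an interior point that is not a node, they are concave and uniformly bounded, so their differentials are uniformly bounded.

The same bound holds near a node, in the standard coordinates. Through each nearby point off the axes passes a horizontal straight line. There also passes a straight line of the form $x=c$ with $c>0$, or $x-y_+=c$ with $c<0$. Both lines miss the node and extend a definite distance in each direction. Concavity along them bounds the differential.

The differentials are integral, so only finitely many occur locally. Hence, on a small convex chart or on either half of a neighborhood of a node, $F_*$ is concave with finitely many differentials. It is thus the minimum of finitely many affine functions.

So $F_*$ is piecewise affine, and the set where it is not affine is a finite graph. The legs lie in this graph, so they have end points in the core of $F_*$. Therefore $F_*$ is a front. It prolongs $F$ and is maximal. ∎

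### 3.3 Mutations

Let $z$ be a point of the frontier of $K$ that is not a node. Suppose some legs leave $z$ in the direction $w$. Take the node on them that is nearest to $z$, and slide it through $z$ a short distance along the ray $-w$. We call this a *mutation at $z$*.

By (2.1), the same function $F$ is a front on the new surface. If the ray $-w$ lies in $K$, the node becomes free. Otherwise it is active, and its leg is the short segment back to $z$.

The following observation tells us which node to move.

**Lemma 3.4.** *Let $u_0,\dots,u_m$ be integral covectors spanning $(\mathbb R^2)^*$. Put $f=\min_j u_j$ and $S=\operatorname{conv}(\pm u_0,\dots,\pm u_m)$. Suppose that $[u_i,u_{i'}]$ is an edge of $S$ containing none of the points $-u_j$, and let $w$ be its primitive inner normal. Then $f(w)<0$, the function $f$ is not linear near $w$, and*
$$|f(-w)|\le|f(w)|.$$
*Equality holds only if every $u_j$ lies on that edge, and then $f(-w)>0$.*

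*Proof.* The edge lies on a line $\{u\mid u(w)=-p\}$ with $p>0$. The hypotheses give $-p\le u_j(w)<p$ for all $j$, and the value $-p$ is attained by both $u_i$ and $u_{i'}$. So $f(w)=-p$, and $f$ is not linear near $w$. Moreover $f(-w)=-\max_j u_j(w)$ lies in $(-p,p]$. It equals $p$ only if $u_j(w)=-p$ for every $j$. ∎

**Proposition 3.5.** *Let $z$ be a point of the frontier of $K$ that is not a node, and suppose that $K$ has non-empty interior near $z$. Let $A$ be the set of nodes whose legs end at $z$, and let $P$ be the sum of their indices. After finitely many mutations at $z$, the following holds.*

- *Near $z$ we have $F-T=\min(0,u)$ for a primitive covector $u$.*
- *Each $a\in A$ is free, and is joined to $z$ by a short segment of its eigenline.*
- *The primitive directions $w_a$ of these segments satisfy $\sum_{a\in A}u(w_a)\le P$. The inequality is strict if the original legs left $z$ in at least two directions.*

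*Proof.* At any stage, let $u_0,\dots,u_m$ be the linear pieces of $F-T$ outside $K$, in angular order. Thus $m$ is the number of directions of legs at $z$. Let $w_a$ be the direction from $z$ to $a\in A$, and put
$$f=\min_j u_j,\qquad \Sigma=\sum_{a\in A}|f(w_a)|.$$
Initially $\Sigma=P$.

The $u_j$ lie in the cone $C$ dual to $K$, which contains no line. They are the non-zero vertices of $\operatorname{conv}(0,u_0,\dots,u_m)$, and $u_0,u_m$ are the vertices adjacent to $0$. Hence $u_j=\alpha u_0+\beta u_m$ with $\alpha,\beta\ge0$ and $\alpha+\beta\ge1$. It follows that
$$f=F-T\ \text{ outside }K,\qquad f=\min(u_0,u_m)\ge0\ \text{ on }K .$$
On $K$, the functions $u_0$ and $u_m$ are the primitive affine functions defining the two sides of $K$.

We claim that a mutation does not increase $|f|$ at any point near $z$. Outside $K$ the function is unchanged. Let $v$ be the direction in which the node moves. If $v$ is not in the interior of $K$, then the affine structure of $K$ is unchanged, and so is $f$.

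Otherwise $v$ divides $K$ into two sectors. By (2.1), the new $u_0$ equals the old one on the sector adjacent to the side $\{u_0=0\}$. On the other sector it equals $u_0-u_0(v)|\nu|$, where $\nu$ is a primitive covector vanishing on $v$. Since $u_0(v)>0$, this is at most $u_0$. The same holds for $u_m$. So $f$ does not increase on $K$, where it remains non-negative. This proves the claim.

Now suppose $m\ge1$. The polygon $S=\operatorname{conv}(\pm u_j)$ has at least four vertices, all in $C\cup-C$. So it has at least two vertices in $C$, and hence an edge contained in $C$. No $-u_j$ lies in $C$. Lemma 3.4 therefore provides the direction $w$ of a leg with $|f(-w)|\le|f(w)|$. Perform the mutation in this direction.

If $m\ge2$, the inequality is strict and $\Sigma$ drops. If $m=1$, then $f(-w)>0$, so the node becomes free, and $\Sigma$ does not increase. In both cases the pair
$$(\Sigma,\ \text{number of active nodes in }A)$$
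decreases lexicographically. We therefore reach $m=0$ after finitely many steps. At that stage $f=u$ and $\Sigma=\sum u(w_a)$. ∎

### 3.4 Collapsing the core

**Theorem 3.6.** *Every nodal surface without corners is slide equivalent to one with a front whose core is a point, a straight segment or a closed straight line. If the core is a point, there are no free nodes. Otherwise the free nodes lie in the relative interior of the core, and their eigenlines run along it.*

*Proof.* Among all fronts on all surfaces in the slide equivalence class, choose one of least complexity. By Lemma 3.3 we may assume that it is maximal.

**Step 1: nodes on the frontier of the core.** Let $a$ be such a node. Suppose that $F$ decreases along one of the two rays of its eigenline. Slide $a$ a little along that ray. By (2.1), $F$ is still a front, and $a$ is now active. This lowers the number of free nodes, which is impossible.

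So $F=T$ on the eigenline near $a$. On each side of the eigenline, $F-T$ is concave and homogeneous, and vanishes on the bounding line. It is therefore linear there, and equals either $0$ or $-|y|$. In particular, $K$ is a half-plane or a line near $a$, and no leg ends at $a$.

At all its other points $K$ is locally a convex cone. Being connected, $K$ is a surface with boundary, a straight segment, a closed straight line or a point. In the last three cases the theorem follows. Suppose from now on that $K$ is a surface.

**Step 2: raising a front.** Suppose that at each point of the frontier of $K$ the legs have at most one direction. Near the frontier, $F-T=\min(0,g)$. Here $g$ is locally primitive affine, except at the end of a leg, where it is the minimum of the two adjacent pieces. These local functions $g$ agree on overlaps.

For small $\delta>0$, redefine $F$ on $K$ to be $T+\min(g,\delta)$ near the frontier and $T+\delta$ elsewhere. The result is a front of height $T+\delta$. The legs continue straight, with the same slopes and bends. The nodes on the frontier of $K$ become parked.

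If there are no such nodes, this is a prolongation. Since $F$ is maximal, one of two things must therefore happen:

- (i) some node lies on the frontier of $K$;
- (ii) at some point of the frontier, the legs have at least two directions.

**Step 3: lowering the complexity.** Apply Proposition 3.5 at each point where a leg ends. The mutations at different points do not interfere. No legs remain, so we may raise the front as in Step 2.

Consider a node $a$ that was active at the start, and whose leg ended at $z$. If $u(w_a)=0$, it is now parked. If $u(w_a)>0$, it is free, provided $\delta$ is small. In that case slide it back towards $z$, to a level between $T$ and $T+\delta$. By (2.1) it becomes active, with index $u(w_a)$. The new legs are disjoint or nested, so we again have a front.

Every free node of the new front was free at the start, and the sum of the indices has not increased. In case (i) the number of free nodes has dropped. In case (ii) the sum of the indices has dropped. Either way the complexity is smaller, which is a contradiction. ∎

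## 4 Normal forms

Fix a front as in Theorem 3.6. By Lemma 3.2, the surface is a disk if the core is a point or a segment. It is an annulus or a Möbius band if the core is a circle. This section standardizes the germ of $(B,F)$ along the core. By the next lemma, this is enough.

**Lemma 4.1.** *Let $B$ and $B'$ have connected boundaries and carry fronts of the same height. Suppose that their germs along the cores are isomorphic, and that their parked nodes have the same heights, counted with multiplicity. Then $B$ and $B'$ are slide equivalent.*

*Proof.* By (3.1), the germ determines the ends of the legs and the number of nodes on each. Slide the active nodes up their legs to corresponding positions near the cores. Then $\{F\ge s\}\cong\{F'\ge s\}$ for some $s$ close to $T$.

The sets $\{F\le s\}$ and $\{F'\le s\}$ are bands. Their length functions agree near $s$ and change slope at the same levels, so they are equal. Now apply Lemma 2.4. ∎

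### 4.1 Points and segments

Suppose the core is a point. By (3.1), the linear pieces of $F-T$ are the vertices of a $T$-polygon $Q$, and the germ is that of $B(Q,T)$ at the origin. By Theorem 2.5, mutations bring $Q$ to a form that depends only on the number $n$ of active nodes, together with a parity if $n=4$.

Suppose now that the core is a segment of length $\ell$.

**Lemma 4.2.** *After mutations at an end point $z$ of the core, there is a chart centered at $z$ in which*
$$F-T=\min(y,\,-y,\,x+by),\qquad b\in\mathbb Z .$$
*Exactly two legs then end at $z$.*

*Proof.* Perform mutations at $z$ so as to minimize the sum of the indices of the legs ending there. Nodes that become free land on the core, with their eigenlines along it.

Let $u_0,\dots,u_m$ be the pieces of $F-T$ in angular order. They lie in the half-plane $C$ dual to the ray $K$. The pieces $u_0$ and $u_m=-u_0$ lie on the boundary of $C$, and the others in its interior. Also $m\geq2$.

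Suppose that $S=\operatorname{conv}(\pm u_j)$ has two vertices in the interior of $C$. Then it has an edge there, and by Lemma 3.4 some mutation lowers the sum. Otherwise $S$ is a parallelogram with vertices $\pm u_0,\pm u_j$, which forces $m=2$. Thus $m=2$, and every configuration with $m\ge3$ admits a mutation that lowers the sum.

Suppose that two nodes lie in the same direction $w$, say the one between $u_0$ and $u_1$, and let $p$ be their index. On $-w$ the minimum of the pieces is $-p$, and it is attained only by $u_2=-u_0$. Mutating one of the two nodes thus preserves the sum and creates a third direction. A further mutation then lowers the sum, which is impossible.

So there are exactly two legs, with indices $p_1$ and $p_2$. By (3.1),
$$p_1^2=|\det(u_0,u_1)|=|\det(u_1,u_2)|=p_2^2 .$$
Write $p=p_1=p_2$, and choose a basis with $u_0=(0,1)$ and $u_1=(p^2,b)$. By (3.1) again,
$$\gcd(p^2,b-1)=\gcd(p^2,b+1)=p .$$
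Hence $p$ divides $2$. If $p=2$, then $b$ is odd and one of $b\pm1$ is divisible by $4$, a contradiction. So $p=1$. ∎

Apply Lemma 4.2 at both ends, and let $r$ be the number of free nodes afterwards. The total number of active and free nodes is then $n=4+r$.

Continue the chart at the left end affinely along each side of $K=[0,\ell]\times\{0\}$. To the right of $j$ free nodes, $(x+jy_+,y)$ is an affine chart. Therefore, near $K$,
$$F-T=\min\big(y,\ -y,\ x+by,\ \ell-x-ry_++b'y\big) \tag{4.1}$$
for some $b,b'\in\mathbb Z$. The shears $x\mapsto x+jy$ change $b$ arbitrarily and preserve $b+b'$. So, up to slides along $K$, the germ is determined by $\ell$, $r$ and $b+b'$.

**Lemma 4.3.** *Slides can change $b+b'$ by $\pm2$, keeping $F$, $\ell$ and $r$ fixed. If $r\ge1$, they can also change it by $-1$.*

*Proof.* Normalize $b=1$, and mutate the node on the negative $y$-axis. The new chart at the left end is $(x,y')$, where $y'=y+\min(x,0)$. It agrees with the old chart on $x\ge0$. In it,
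$$F-T=\min(y',\,-y',\,x-y'),$$
so $b$ has dropped by $2$. By symmetry, mutating the other node raises $b$ by $2$.

Let $r\ge1$, and again normalize $b=1$. Slide the first free node through the left end, where it becomes active. In the new chart $(X,y)$, with $X=x+y_+$, we have
$$F-T=\min(y,\ X+y,\ X,\ -y).$$
Mutate the node on the negative $y$-axis. With $y'=y+\min(X,0)$, this gives
$$F-T=\min(y',\ X,\ X-y',\ -y').$$
This is what the first slide would have produced from $b=0$. Sliding the node on the negative $X$-axis back onto $K$ therefore gives (4.1) with $b=0$ and the same $b'$. ∎

**Definition 4.4.** A *label* is a tuple $(T,\ell,n;a_1,\dots,a_k)$ as in Result (B), together with a parity $\varepsilon\in\{0,1\}$ if $n=4$. A *normal form* with this label is a nodal disk with a front of height $T$, parked nodes at the heights $a_1,\dots,a_k$, and the following germ along the core.

- If $\ell=0$, it is the germ given by a $T$-polygon $Q$ with $n(Q)=n$. When $n=4$, the class of $Q$ is that of $S^2\times S^2$ for $\varepsilon=0$, and the other one for $\varepsilon=1$.
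- If $\ell>0$, it is the germ (4.1) with $r=n-4$. When $n=4$, we require $b+b'\equiv\varepsilon \pmod 2$.

**Theorem 4.5.** *Every nodal disk without corners is slide equivalent to a normal form. For each label a normal form exists, and it is unique up to slide equivalence.*

*Proof.* Near the core, the level $s$ has length $2\ell+(12-n)(T-s)$. This follows from Theorem 2.5 if $\ell=0$, and by measuring the four sides in (4.1) if $\ell>0$. By Lemma 2.4, the length of an arbitrary level is
$$L(s)=2\ell+(12-n)(T-s)-\sum_{i=1}^k(a_i-s)_+ . \tag{4.2}$$
The last inequality in Result (B) says that $L(0)>0$. The first claim now follows from Theorem 3.6 and Lemma 4.2. Uniqueness follows from Theorem 2.5 and Lemmas 4.1 and 4.3.

For existence, note that $L$ is concave, with $L(0)>0$ and $L(T)\geq0$. So it is positive on $[0,T)$. Take a neighborhood $\{F\ge s\}$ of the core, with the active nodes slid into it, and attach the band with length function $L|_{[0,s]}$. ∎

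### 4.2 Circles

**Proposition 4.6.** *Every nodal annulus is slide equivalent to a band. Every nodal Möbius band is slide equivalent to one with a front that has no active nodes and whose core is a circle. Its slide equivalence class is then determined by the height $T$, the length $\ell$ of the core, the number $r$ of free nodes, the heights $a_i$ of the parked nodes and, if $r=0$, a parity.*

*Proof.* The core in Theorem 3.6 is a closed straight line, and $F=T-|y|$ near it. So there are no legs.

If the core is two-sided, the function equal to $F$ on one side and to $2T-F$ on the other makes $B$ a band.

If it is one-sided, take a chart $(x_0,y_0)$ at a base point of the core, and continue it along each side as before. After one turn we obtain functions $x,y$ with
$$x_0=x+ry_+-\ell+by,\qquad y_0=-y,$$
for some $b\in\mathbb Z$. Up to slides, the germ is determined by $\ell$, $r$ and $b$. The shear $x\mapsto x+y$ changes $b$ by $2$. Moving the base point past a free node changes $b$ by $\pm1$. So only the parity of $b$ matters, and only if $r=0$. Lemma 4.1 finishes the proof. ∎

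For a Möbius band, the boundary has length
$$2\ell-rT-\textstyle\sum_i a_i. \tag{4.3}$$

## 5 Recovering the normal form from the total space

An *exceptional class* is the class of an embedded symplectic sphere of square $-1$. This section shows that the parked nodes correspond to the exceptional classes of small area, and deduces the main results.

### 5.1 Disks

Let $(M,\omega)$ be the total space of a normal form. Remove the parked nodes using Theorem 2.3(3). This exhibits $M$ as a blow-up of the total space $M^\circ$ of the normal form with label $(T,\ell,n)$. Let $E_1,\dots,E_k$ be the resulting exceptional classes, so that $\omega(E_i)=a_i$.

**Lemma 5.1.** *We have*
$$[\omega]=Tc_1+\ell\,\Phi+\sum_{i=1}^k(T-a_i)E_i . \tag{5.1}$$
*Here $\Phi=0$ if $\ell=0$. If $\ell>0$, then $\Phi$ is the class of an embedded symplectic sphere of square zero, and $\Phi\cdot E_i=0$. If $n=4$, the intersection form of $M^\circ$ is even exactly when $\varepsilon=0$.*

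*Proof.* A blow-up of capacity $a$ adds $(T-a)E$ to $[\omega]-Tc_1$. So it suffices to prove the formula for $M^\circ$.

Suppose $\ell>0$. Removing the free nodes amounts to $r$ blow-downs of capacity $T$, which do not affect the formula. By Theorem 4.5, what remains is equivalent to a Delzant trapezoid
$$\{\min(y,\,-y,\,x,\,\ell-x+\varepsilon y)\ge-T\},\qquad \varepsilon\in\{0,1\}.$$
Its toric surface is $S^2\times S^2$ if $\varepsilon=0$, and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ if $\varepsilon=1$. Its symplectic class is $Tc_1+\ell\Phi$, where $\Phi$ is the fiber class. In $M$, the class $\Phi$ is represented by a sphere over a straight segment that crosses the core and misses the nodes. The same trapezoids with $\ell=0$ settle the parity claim in that case.

Suppose $\ell=0$, so that the base of $M^\circ$ is $B(Q,T)$. The group $H_2(M^\circ\smallsetminus D)$ is generated by cycles made of pieces of the central fiber and of Lagrangian vanishing disks over the legs. So $\omega$ vanishes on this group, and hence on every class orthogonal to $[D]=c_1$. Thus $[\omega]$ is a multiple of $c_1$. Now $\omega(D)=(12-n)T$, while $c_1^2=12-\chi(M^\circ)=12-n>0$. So the multiple is $T$. ∎

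**Lemma 5.2.** *The exceptional classes of area less than $T$ are exactly $E_1,\dots,E_k$.*

*Proof.* Let $E$ be any other exceptional class. For a generic tame almost complex structure, the classes $E$, $E_i$ and (if $\ell>0$) $\Phi$ are represented by holomorphic spheres (cf. McDuff [10]). Positivity of intersections gives $E\cdot E_i\ge0$ and $E\cdot\Phi\ge0$. Since $c_1\cdot E=1$, formula (5.1) gives $\omega(E)\ge T$. ∎

**Theorem 5.3.** *Two nodal disks are equivalent if and only if their total spaces are symplectomorphic. If they have no corners, they are then slide equivalent. The equivalence classes are in bijection with the labels.*

*Proof.* Equivalent disks have symplectomorphic total spaces, by Theorem 2.3(2). For the converse, trade all corners. By Theorem 4.5, it suffices to show that two normal forms with the same total space $(M,\omega)$ have the same label.

Let their heights be $T\le \tilde T$, and their length functions $L$ and $\tilde L$. By Theorem 2.3 and (4.2), both functions have value $c_1\cdot[\omega]$ and slope $\chi(M)-12$ at $s=0$. By Lemma 5.2, the heights of their parked nodes below $T$ are the areas of the exceptional classes of $M$ that are less than $T$. Hence $L=\tilde L$ on $[0,T]$. On the other hand,
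$$\int_0^T L\,ds=\operatorname{vol}(M,\omega)=\int_0^{\tilde T}\tilde L\,ds ,$$
and $\tilde L>0$ on $[0,\tilde T)$. Therefore $T=\tilde T$, and the numbers $a_i$ agree.

It follows that $\ell=L(T)/2$ and $n=\chi(M)-k$ agree as well. Finally, if $n=4$, then $\varepsilon$ is the parity of the lattice orthogonal to the exceptional classes of area less than $T$, by Lemmas 5.1 and 5.2. ∎

### 5.2 Annuli and Möbius bands

**Theorem 5.4.** *Two nodal surfaces that are not disks are slide equivalent if and only if their triples $(M,\omega,D)$ are symplectomorphic.*

*Proof.* One direction is Theorem 2.3(2). For the other, we recover the data of Proposition 4.6 from the triple. The number of components of $D$ distinguishes annuli from Möbius bands.

Removing all nodes exhibits $M$ as a blow-up of a sphere bundle over $\mathbb T^2$. Let $\Phi$ be the fiber class and $E_i$ the classes of the blow-ups. Every spherical class is a combination of these. So $\Phi$ is the only spherical class with square $0$ and Chern number $2$. Likewise, the exceptional classes are the $E_i$ and the $\Phi-E_i$.

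For a band, let $G$ vanish on the boundary circle below the component $D_0$ of $D$, and remove all nodes towards that circle. The range of $G$ is $[0,\omega(\Phi)]$. The levels of the nodes are the areas of the exceptional classes $E$ with $E\cdot D_0=1$. Also $L(0)=\omega(D_0)$ and $L'(0)=-D_0\cdot D_0$. So $L$ is determined, and Lemma 2.4 applies.

For a Möbius band, $2T=\omega(\Phi)$. A node at height $a\le T$ contributes two exceptional classes, of areas $a$ and $2T-a$. This determines $r$ and the $a_i$. Then $\omega(D)$ determines $\ell$, by (4.3). If $r=0$, the lattice orthogonal to the exceptional classes of area less than $T$ is the intersection lattice of the sphere bundle. That bundle is trivial exactly when $b$ is even (cf. Li, Min and Ning [8, Section 2]). So the parity is determined too. ∎

### 5.3 Toric and monotone manifolds

By Leung and Symington [6], every almost-toric base of a rational surface is a disk. Theorem 5.3 therefore has the following consequence.

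**Corollary 5.5.** *Every almost-toric base of a closed symplectic toric four-manifold is equivalent to its Delzant polygon.*

In the monotone case we can list the bases themselves, and not only their equivalence classes. For this, allow all positions of the nodes in the construction of $B(Q,T)$. Nodes on the same line may coincide, possibly at the origin. One node with $p=1$ may also be left at a vertex, as a corner.

**Corollary 5.6.** *Let $(M,\omega)$ be a closed four-manifold with $[\omega]=\lambda c_1$ and $\lambda>0$. Then every almost-toric base of $M$ is of the form $B(Q,\lambda)$. For $\mathbb{CP}^2$, the polygons $Q$ that occur are exactly those of the weighted projective planes $\mathbb P(a^2,b^2,c^2)$ with $a^2+b^2+c^2=3abc$.*

*Proof.* Since $c_1^2>0$, the base is a disk by [6]. For its normal form, (5.1) reads
$$(\lambda-T)c_1=\ell\,\Phi+\textstyle\sum_i(T-a_i)E_i .$$
Pair this with $\Phi$ if $\ell>0$, and with $c_1+\sum E_i$ if $\ell=0$. In both cases we get $\lambda=T$. Pairing with $c_1$ then gives $2\ell+\sum(T-a_i)=0$. So $\ell=0$ and $k=0$, and the base is equivalent to some $B(Q,\lambda)$.

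In such a surface, the eigenline of each node is a line through the origin, running from boundary to boundary. A slide thus moves a node along its ray, or through the origin, in which case it mutates $Q$. Trades and their inverses take place at the ends of these rays. So the family of surfaces $B(Q,\lambda)$ is closed under all the surgeries, and it contains the given base.

For $\mathbb{CP}^2$ we have $n(Q)=3$. By Theorem 2.5, these polygons are the mutations of the polygon of $\mathbb P^2$, and these are the stated triangles [5, Section 2.2]. ∎

Thus the mutations used by Vianna [17, 18] produce every almost-toric base of a monotone del Pezzo surface.
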